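\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\P{{\mathbb P}}
\def\Qb{\overline{\Q}}
\def\hh{\widehat{h}}
\def\M{{\mathcal M}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\id}{id}

\title[]{Small Points on Curves for Split Endomorphisms of $\P^N\times\P^1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be an arbitrary endomorphism of $\P^N$ and let $g$ be a non-exceptional rational map, both of degree at least two and defined over a number field. Suppose that a curve in $\P^N\times\P^1$ with non-constant projections contains infinitely many preperiodic points, or infinitely many iterated preimages of a point. We show that some $(f^k,g^l)$ maps the curve into an invariant subvariety that is generically finite over its image in $\P^N$. The result holds more generally for points of small height and in one-parameter families. It extends the Baker--DeMarco principle on simultaneously preperiodic points to the case where one of the two systems is any polarized endomorphism, of any dimension.
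\end{abstract}
\maketitle

\section{Introduction}

Let $\varphi$ be a polarized endomorphism of a projective variety over a number field. Its preperiodic points have canonical height zero, and the iterated preimages of any algebraic point have heights tending to zero. Zhang's dynamical Manin--Mumford and Bogomolov conjectures \cite{Zhang06} express the expectation that a subvariety can contain a dense sequence of such small points only for a dynamical reason. This problem is closely tied to the Preimages Question of Matsuzawa, Meng, Shibata, and Zhang \cite[Question 8.4(1)]{MMSZ}. Indeed, Zhong's solution of that question on $(\P^1)^n$ \cite{Zhong} rests on the classification, by Ghioca, Nguyen, and Ye \cite{GNY18,GNY19}, of the subvarieties of $(\P^1)^n$ with dense preperiodic points.

For products of lines the subject is well developed, also in families. There the guiding principle, due to Baker and DeMarco \cite{BD,DeMarco}, is that two marked points which are simultaneously preperiodic at infinitely many parameters are dynamically related. It was established by Favre and Gauthier for polynomials \cite{FG}, and by Ji and Xie for critical points of rational maps \cite{JX}. See also \cite{MaSc,JY}, and \cite{Cancel} for arbitrary marked points on $\P^1$. In all of these works every factor has dimension one. For non-split maps in higher dimension there are results about particular classes, such as plane polynomial maps \cite{DFR}, and about general maps \cite{GT}.

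Our main result allows one factor to be an arbitrary endomorphism of $\P^N$. Recall that a rational map is \emph{exceptional} if it is a Latt\`es map, or is conjugate to $z^{\pm e}$ or to a Chebyshev polynomial up to sign. Let $B$ be a smooth irreducible quasi-projective curve over $\Qb$ and let $F=\Qb(B)$. We regard a family $f=(f_t)_{t\in B}$ of endomorphisms of $\P^N$ of degree $d$ as a map over $F$, and a morphism $a:B\to\P^N$ as an $F$-point. Its geometric canonical height is $\hh_f(a)=\lim d^{-m}\deg\big(t\mapsto f_t^m(a(t))\big)$.

\begin{thm}\label{thm:main}
Let $f$ and $g$ be families of endomorphisms of $\P^N$ and $\P^1$ over $B$, of degrees $d,e\ge2$, with $g$ not exceptional over $\overline F$. Let $a:B\to\P^N$ and $b:B\to\P^1$ satisfy $\hh_f(a)>0$ and $\hh_g(b)>0$. Suppose that there are distinct parameters $t_1,t_2,\ldots\in B(\Qb)$ with
$$\hh_{f_{t_s}}(a(t_s))+\hh_{g_{t_s}}(b(t_s))\longrightarrow0.$$
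Then there are integers $k,l\ge1$ with $d^k=e^l$ and a geometrically irreducible subvariety $Z\subset\P^N\times\P^1$ over $F$ such that
\begin{enumerate}
\item $(f^k,g^l)(Z)=Z$ and $(f^k(a),g^l(b))\in Z$;
\item $Z$ is generically finite over its image in $\P^N$, and $Z$ maps onto $\P^1$.
\end{enumerate}
\end{thm}

Thus $g^{l}(b)$ is an algebraic function of $f^{k}(a)$, through a correspondence that respects the dynamics. Every polarized endomorphism extends to a projective space \cite{Fak}, so the theorem covers all polarized first factors. The case $N=1$ should not be regarded as new. For constant maps we obtain the following.

\begin{cor}\label{cor:const}
Let $f:\P^N\to\P^N$ and $g:\P^1\to\P^1$ be endomorphisms over $\Qb$ of degrees $d,e\ge2$, with $g$ not exceptional. Let $C\subset\P^N\times\P^1$ be an irreducible curve over $\Qb$ on which both projections are non-constant. Suppose that $C$ contains a sequence of distinct points along which $\hh_f+\hh_g\to0$; for instance, infinitely many preperiodic points, or infinitely many iterated preimages of one point. Then there are $k,l\ge1$ with $d^k=e^l$ such that $(f^k,g^l)(C)$ lies in an $(f^k,g^l)$-invariant irreducible subvariety $Z$ over $\Qb$ satisfying \textup{(2)}.
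\end{cor}

Call $f$ \emph{fibered} if, for some $k\ge1$ and some rational map $h$, there is an irreducible $(f^k,h)$-invariant subvariety of dimension at least two satisfying (2). In that case a periodic subvariety of $\P^N$ of dimension at least two is swept out by an invariant one-parameter family of hypersurfaces. For all other $f$ the classification is complete.

\begin{cor}\label{cor:class}
Let $f$ and $g$ be as in Corollary \ref{cor:const}, and assume that $f$ is not fibered.
\begin{enumerate}
\item[(a)] An irreducible curve in $\P^N\times\P^1$ over $\Qb$ with non-constant projections contains a sequence of distinct points with $\hh_f+\hh_g\to0$ if and only if it is preperiodic under $(f^k,g^l)$ for some $k,l\ge1$.
\item[(b)] Let $\gamma_0,\gamma_1,\ldots:\P^1\to\P^N$ be non-constant morphisms, all defined over one number field, with $f\circ\gamma_{m+1}=\gamma_m\circ g$. Then the curves $\gamma_m(\P^1)$ all belong to a single periodic cycle of curves.
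\end{enumerate}
\end{cor}

Part (b) bears on the Preimages Question for a subvariety that is not invariant. Matsuzawa and Sano \cite{MS} construct counterexamples to this variant from commuting maps. Applied to a rational curve, their construction gives a tower $\gamma_m$ of the shape considered in (b). So when $f$ is not fibered, it can produce a counterexample only if the induced map $g$ is exceptional.

\begin{rmk}
We do not settle the Preimages Question itself. We also do not know whether $Z$ can be taken to be a curve when $f$ is fibered, and we do not treat two factors of dimension greater than one.
\end{rmk}

The proof uses arithmetic equidistribution twice. The first use is the standard one from \cite{BD}: the two marked points define proportional measures on $B$. The second takes place on the total space of the product. If $a$ and $b$ are unrelated, it shows that their iterates become statistically independent. Together, these facts let us copy the local geometry of the Julia set of $g$, at any repelling cycle, onto a holomorphic disc through one fixed periodic point of $f$. The finitely many multipliers at that point then control all the multipliers of $g$, contradicting a theorem of Ji, Xie, and Zhang \cite{JXZ}.

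Several tools are borrowed. Applying equidistribution on an auxiliary product goes back to Ullmo and Zhang \cite{Ullmo,Zhang98}. The count of univalent inverse branches is Lyubich's \cite{Lyubich}, and normality through bounded lifts is Ueda's \cite{Ueda}. Measures on spaces of holomorphic graphs appear in \cite{BBD}, and the passage from parameter space to a single dynamical plane is central to \cite{JX}.

\section{Proof of the Main Theorem}

We fix an embedding $\Qb\subset\C$ and normalize $dd^c$ so that $dd^c\log|z|=\delta_0$. Removing finitely many points from $B$ affects neither the hypotheses nor the conclusion. We therefore assume that $B(\C)$ is hyperbolic, and that $f$ and $g$ have homogeneous lifts $\tilde f_t$ and $\tilde g_t$ with coefficients regular on $B$. The Green function
$$G_f(t,z)=\lim_{m\to\infty}d^{-m}\log\|\tilde f_t^m(z)\|$$
is continuous and plurisubharmonic on $B(\C)\times(\C^{N+1}\setminus\{0\})$, and $G_f(t,z)-\log\|z\|$ is bounded locally in $t$. It defines a positive closed current $T_f$ on $B\times\P^N$ with $f^*T_f=dT_f$. We write $T_{f_t}$ for its restriction to a fiber. We define $G_g$ and $T_g$ in the same way. The restriction of $T_g$ to a fiber is the equilibrium measure $\mu_{g_t}$, whose support is the Julia set $J(g_t)$.

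The measures $\mu_a=(\id,a)^*T_f$ and $\mu_b=(\id,b)^*T_g$ on $B(\C)$ have continuous potentials, hence no atoms. Their masses are $\alpha=\hh_f(a)$ and $\beta=\hh_g(b)$; see \cite{GV}. By \cite[Theorem 6.1.1]{YZ}, there is a nef adelic line bundle $\overline L_f$ on $B\times\P^N$ with curvature $T_f$ and height function $(t,x)\mapsto\hh_{f_t}(x)$, and likewise $\overline L_g$. Sums and pullbacks of nef adelic line bundles are nef.

We use three known results. A sequence of points of a variety is \emph{generic} if every proper closed subset contains only finitely many of its terms.

\begin{thm}[{Yuan--Zhang \cite[\S\S5.3--5.4]{YZ}}]\label{thm:YZ}
Let $V$ be a geometrically irreducible quasi-projective variety over a number field $K\subset\C$. Let $\overline H$ be a nef adelic line bundle on $V$ such that the measure $c_1(\overline H)^{\dim V}$ on $V(\C)$ is nonzero. Then this measure is finite, and the Galois orbits of any generic sequence with $h_{\overline H}\to0$ equidistribute to the associated probability measure.
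\end{thm}

\begin{thm}[\cite{Guedj,DNT}]\label{thm:erg}
Let $f$ be an endomorphism of $\P^N_\C$ of degree $d\ge2$, and let $X=f(X)$ be an irreducible subvariety of dimension $n\ge1$. The probability measure $\mu_X=T_f^n\wedge[X]/\deg X$ is invariant and ergodic, and its support contains a periodic point.
\end{thm}

The cited papers treat rational maps of smooth varieties with dominant topological degree. They apply to the lift of $f$ to a resolution of $X$, whose dynamical degrees are $1,d,\ldots,d^n$ and whose equilibrium measure projects to $\mu_X$.

\begin{thm}[Ji--Xie--Zhang \cite{JXZ}]\label{thm:JXZ}
Let $g\in\C(z)$ be a non-exceptional rational map of degree at least two. As $\lambda$ runs over the nonzero multipliers of the cycles of $g$, the numbers $\log|\lambda|$ span an infinite-dimensional $\Q$-vector space.
\end{thm}

We begin with a compactness property of holomorphic discs on which the Green current is prescribed.

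\begin{lem}\label{lem:compact}
Let $D$ be a disc and let $(\phi_m,\sigma_m):D\to B\times\P^N$ be holomorphic maps with $(\phi_m,\sigma_m)^*T_f=dd^cw_m$, where the $w_m$ are continuous. Suppose that $\phi_m\to\phi:D\to B$ and $w_m\to w$ locally uniformly. Then a subsequence of $(\sigma_m)$ converges locally uniformly to a map $\sigma$ with $(\phi,\sigma)^*T_f=dd^cw$.
\end{lem}

\begin{proof}
Lift $\sigma_m$ to $\tilde\sigma_m:D\to\C^{N+1}\setminus\{0\}$. The function $G_f(\phi_m,\tilde\sigma_m)-w_m$ is harmonic, so it is the real part of a holomorphic function $h_m$. After multiplying $\tilde\sigma_m$ by $\exp(-h_m)$ we have $G_f(\phi_m,\tilde\sigma_m)=w_m$. Hence $\log\|\tilde\sigma_m\|$ is locally uniformly bounded, both above and below. By Montel's theorem a subsequence converges to a nowhere vanishing map $\tilde\sigma$, and $G_f(\phi,\tilde\sigma)=w$ by continuity.
\end{proof}

The same proof applies to a single complex endomorphism, viewed as a constant family. The next proposition is the rigidity statement behind the theorem.

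\begin{prop}\label{prop:rigid}
Let $f$ and $X$ be as in Theorem \ref{thm:erg}, and let $g\in\C(z)$ have degree $e\ge2$. Let $D\subset\P^1$ be a disc meeting $J(g)$, let $c>0$, and let $\Sigma$ be the set of holomorphic maps $\sigma:D\to X$ with $\sigma^*T_f=c\,\mu_g|_D$. Suppose that
$$\mu_X\big(\{\sigma(y):\sigma\in\Sigma\}\big)>0\qquad\text{for every }y\in J(g)\cap D.$$
Then $g$ is exceptional.
\end{prop}

\begin{proof}
Fix a periodic point $Q\in\supp\mu_X$, of period $q$. Let $\theta_1,\ldots,\theta_N$ be the eigenvalues of the derivative of $f^q:\P^N\to\P^N$ at $Q$. Let $W$ be the $\Q$-vector space spanned by the numbers $\log|\theta_i|$ with $\theta_i\ne0$. We will show that every repelling multiplier $\lambda$ of $g$ satisfies
\begin{equation}\label{eq:span}
\log|\lambda|\in\frac{\log e}{\log d}\,W.
\end{equation}
Since $g$ has only finitely many non-repelling cycles, Theorem \ref{thm:JXZ} then gives the result.

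Let $P$ be a repelling point of period $p$ and multiplier $\lambda$. Its iterated preimages are dense in $J(g)$, so $g^s(y)=P$ for some $y\in J(g)\cap D$ and $s\ge0$. Let $\zeta$ be a linearizing coordinate for $g^p$ at $P$, and choose a coordinate $z$ centered at $y$ with $\zeta\circ g^s=z^r$ for some $r\ge1$. Choose $\rho$ with $\rho^r=\lambda^{-1}$, so that $|\rho|<1$. Let $\nu$ be the restriction of $\mu_g$ to a small disc $\Delta=\{|z|<\varepsilon\}\subset D$. This measure is nonzero and has a continuous potential. Since $g^*\mu_g=e\mu_g$, we have
\begin{equation}\label{eq:selfsim}
(z\mapsto\rho z)^*\nu=e^{-p}\nu.
\end{equation}

Let $\mathcal E$ be the set of holomorphic maps $\psi:\Delta\to X$ such that $\psi^*T_f=c'\nu$ for some $c'\in[c,ce^p]$. It is compact by Lemma \ref{lem:compact}, and it contains no constant map. If $\psi\in\mathcal E$ and $m\ge0$, then $(f^m\circ\psi)^*T_f=d^mc'\nu$. So by \eqref{eq:selfsim},
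\begin{equation}\label{eq:rescale}
\big(z\mapsto f^m(\psi(\rho^jz))\big)\in\mathcal E
\quad\text{for some integer $j\ge0$ with}\quad
\Big|j-\frac{m\log d}{p\log e}\Big|\le1.
\end{equation}
Therefore the compact set $E=\{\psi(0):\psi\in\mathcal E\}$ satisfies $f(E)\subseteq E$. It contains $\sigma(y)$ for every $\sigma\in\Sigma$, so $\mu_X(E)>0$. By ergodicity $\mu_X(E)=1$, and hence $E\supseteq\supp\mu_X$. In particular there is $\psi\in\mathcal E$ with $\psi(0)=Q$.

In affine coordinates centered at $Q$, write
$$f^{qm}(\psi(z))=\sum_{v\ge1}A_v(m)z^v,\qquad A_v(m)\in\C^N.$$
Let $\mathfrak m$ be the maximal ideal of $\P^N$ at $Q$. The $i$-th coordinate of $A_v(m)$ is obtained by applying $((f^q)^*)^m$ to the $i$-th coordinate function in $\mathfrak m/\mathfrak m^{v+1}$, and then applying a fixed linear form, namely the coefficient of $z^v$ after composition with $\psi$. The eigenvalues of $(f^q)^*$ on this space are monomials in the $\theta_i$. So $m\mapsto A_v(m)$ is a linear recurrence sequence, and $\limsup_m\|A_v(m)\|^{1/m}$ is either zero or the modulus of such a monomial.

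By \eqref{eq:rescale}, the maps $\psi_m(z)=f^{qm}(\psi(\rho^{j_m}z))$ lie in $\mathcal E$ for suitable integers $j_m=\frac{qm\log d}{p\log e}+O(1)$, and $\psi_m(0)=Q$. By compactness, for each $v$ the Taylor coefficients $A_v(m)\rho^{vj_m}$ are bounded in $m$. A subsequence of $(\psi_m)$ converges to a non-constant map, so for some $v$ these coefficients do not tend to zero. For this $v$,
$$\limsup_{m\to\infty}\frac1m\log\|A_v(m)\|=\frac{vq}{rp}\cdot\frac{\log d}{\log e}\cdot\log|\lambda|.$$
The left side belongs to $W$, which proves \eqref{eq:span}.
\end{proof}

We now return to the hypotheses of Theorem \ref{thm:main}. For the next three statements, let $X\subseteq\P^N$ be a geometrically irreducible subvariety over $F$ with $f(X)=X$ and $a\in X(F)$. Its dimension $n$ is positive because $\hh_f(a)>0$. Let $\mathcal X$ be its closure in $B\times\P^N$, and shrink $B$ so that all fibers $X_t$ are reduced and irreducible. Put $V=\mathcal X\times\P^1$, and choose a number field $K$ over which all these data are defined. For $R\ge1$ let
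$$\Omega_R=\{(f^i(a),g^j(b)):\ i,j\ge0,\ R^{-1}\le d^i/e^j\le R\}\subset(X\times\P^1)(F).$$

Theorem \ref{thm:YZ} applies on $B$ to the sequence $(t_s)$ and to each of the line bundles $(\id,a)^*\overline L_f$ and $\overline M=(\id,b)^*\overline L_g$. So the Galois orbits of the $t_s$ equidistribute to
\begin{equation}\label{eq:equal}
\mu_a/\alpha=\mu_b/\beta.
\end{equation}

\begin{lem}\label{lem:indep}
Suppose that $\Omega_R$ is Zariski dense in $X\times\P^1$. Then there are integers $i_m,j_m\to\infty$ such that $d^{i_m}/e^{j_m}$ has a finite positive limit, and such that the maps
$$\Gamma_m:B\to V,\qquad \Gamma_m(t)=\big(t,f_t^{i_m}(a(t)),g_t^{j_m}(b(t))\big),$$
satisfy
$$(\Gamma_m)_*\mu_b\longrightarrow\eta:=\int\delta_t\otimes\mu_{X_t}\otimes\mu_{g_t}\,d\mu_b(t).$$
\end{lem}

\begin{proof}
List the proper closed subsets of $V$ over $K$ as $Y_1,Y_2,\ldots$. By density we can choose $(i_m,j_m)$ with $R^{-1}\le d^{i_m}/e^{j_m}\le R$ and $\Gamma_m(B)\not\subseteq Y_1\cup\dots\cup Y_m$. Each curve $\Gamma_m(B)$ is itself on the list, so $i_m,j_m\to\infty$.

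Let $\pi:V\to B$ be the projection, and consider the nef adelic line bundle $\overline H=\overline L_f+\overline L_g+\pi^*\overline M$ on $V$. We have
$$h_{\overline H}(\Gamma_m(t))=d^{i_m}\hh_{f_t}(a(t))+(e^{j_m}+1)\hh_{g_t}(b(t)).$$
Fix a metric inducing weak convergence of probability measures on $V(\C)$. For each $m$, take $s$ so large that the point $z_m=\Gamma_m(t_s)$ has height at most $1/m$, lies outside $Y_1\cup\dots\cup Y_m$, and has its Galois orbit measure within distance $1/m$ of $(\Gamma_m)_*\mu_b/\beta$. The sequence $(z_m)$ is generic and its heights tend to zero.

We compute the curvature measure of $\overline H$. The map $f$ has degree $d^n$ on $\mathcal X$ and multiplies $T_f^{n+1}$ by $d^{n+1}$. Comparing masses over relatively compact open subsets of $B$ gives $T_f^{n+1}\wedge[\mathcal X]=0$. Similarly $T_g^2=0$, and also $(\pi^*\mu_b)^2=0$. Hence on $V$,
$$c_1(\overline H)^{n+2}=(n+2)(n+1)\,T_f^n\wedge T_g\wedge\pi^*\mu_b.$$
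All these currents have continuous potentials, so slicing over $B$ shows that the right side is a positive multiple of $\eta$. By Theorem \ref{thm:YZ}, the Galois orbits of the $z_m$ equidistribute to $\eta/\beta$. Thus $(\Gamma_m)_*\mu_b\to\eta$. Finally, pass to a subsequence along which $d^{i_m}/e^{j_m}$ converges.
\end{proof}

Next we cut the curves $\Gamma_m(B)$ into graphs over a fixed disc in $\P^1$. Let $\overline B$ be the smooth compactification of $B$, with a fixed K\"ahler metric.

\begin{lem}\label{lem:sheets}
Let $j_m\to\infty$, and put $u_m(t)=g_t^{j_m}(b(t))$. After passing to a subsequence, there are a disc $D\subset\P^1$, a compact set $S\subset B(\C)$, constants $c_1,c_2>0$, and finite sets $\mathcal S_m$ of holomorphic maps $D\to B$ with the following properties.
\begin{enumerate}
\item[(i)] $J(g_t)\cap D\neq\emptyset$ for every $t\in S$.
\item[(ii)] Every $\phi\in\mathcal S_m$ satisfies $u_m\circ\phi=\id$, and these maps have disjoint images.
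\item[(iii)] $c_1e^{j_m}\le\#\mathcal S_m\le c_2e^{j_m}$.
\item[(iv)] Any sequence of maps $\phi\in\mathcal S_m$, with $m\to\infty$, has a subsequence converging locally uniformly to a constant in $S$.
\end{enumerate}
\end{lem}

\begin{proof}
The map $u_m$ extends to $\overline B$ and has degree at most $c_2e^{j_m}$, for a constant $c_2$. For every smooth probability form $\omega$ on $\P^1$ we have
\begin{equation}\label{eq:pull}
e^{-j_m}u_m^*\omega\longrightarrow\mu_b\quad\text{on }B(\C).
\end{equation}
For the Fubini--Study form this follows from the definition of $G_g$, and any other $\omega$ differs from that form by $dd^c$ of a bounded function. In particular $u_m$ is non-constant for large $m$. By Riemann--Hurwitz, it has $O(e^{j_m})$ critical points, counted with multiplicity. Let $\kappa_m$ be $e^{-j_m}$ times the sum of the Dirac masses at their images. After passing to a subsequence, $\kappa_m$ converges to a finite measure $\kappa$ on $\P^1$.

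For an open disc $D$, let $A_D=\{t:\mu_{g_t}(D)>0\}$. This set is open, since $\mu_{g_t}$ depends continuously on $t$. For each small $\varepsilon$, cover $\P^1$ by finitely many discs of radius $\varepsilon$ whose closures overlap with multiplicity bounded independently of $\varepsilon$. As $\varepsilon\to0$, the sum $\sum_D\kappa(\overline D)$ stays bounded. On the other hand, Julia sets are infinite, so by Fatou's lemma
$$\sum_D\mu_b(A_D)=\int\#\{D:D\cap J(g_t)\ne\emptyset\}\,d\mu_b(t)\longrightarrow\infty.$$
We can therefore choose a disc $D$ and a compact set $S\subset A_D$ whose interior satisfies $\mu_b(S^\circ)>2\kappa(\overline D)$. This gives (i).

Take $\omega$ with compact support in $D$. A component of $u_m^{-1}(D)\subset\overline B$ of degree $r$ over $D$ has mass $r$ for $u_m^*\omega$. If $r\ge2$, it contains at least $r-1\ge r/2$ critical points. So the components of degree at least two have total mass at most $2e^{j_m}\kappa_m(D)$, and $\limsup\kappa_m(D)\le\kappa(\overline D)$. Only boundedly many components meet $\overline B\setminus B$. Applying \eqref{eq:pull} on $S^\circ$, we find $c_1>0$ such that, for large $m$, there are at least $2c_1e^{j_m}$ inverse branches $\phi:D\to B$ of $u_m$ with $\phi(\supp\omega)\cap S\ne\emptyset$.

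These branches have disjoint images, so only $O(e^{j_m/2})$ of the images have area greater than $e^{-j_m/2}$. Let $\mathcal S_m$ consist of the remaining branches. Then (ii) and (iii) hold for large $m$. Since $B(\C)$ is hyperbolic and each branch sends a point of the compact set $\supp\omega$ into $S$, the branches form a relatively compact family of maps $D\to B$. Any limit as $m\to\infty$ has zero area and meets $S$, which gives (iv).
\end{proof}

\begin{prop}\label{prop:nondense}
For every $R\ge1$, the set $\Omega_R$ is not Zariski dense in $X\times\P^1$.
\end{prop}

\begin{proof}
Suppose that it is dense. Take $i_m$, $j_m$ and $\Gamma_m$ from Lemma \ref{lem:indep}, and then $D$, $S$ and $\mathcal S_m$ from Lemma \ref{lem:sheets}. For $\phi\in\mathcal S_m$ write
$$\Gamma_m\circ\phi=(\phi,\sigma_\phi,\id),\qquad\sigma_\phi:D\to\P^N.$$
The invariance of the Green currents gives
\begin{equation}\label{eq:green}
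(\phi,\sigma_\phi)^*T_f=d^{i_m}\phi^*\mu_a,\qquad(\phi,\id)^*T_g=e^{j_m}\phi^*\mu_b.
\end{equation}
By \eqref{eq:equal}, the first measure is $\alpha d^{i_m}/(\beta e^{j_m})$ times the second. These ratios converge to some $c>0$. The second measure has potential $G_g(\phi(y),\tilde y)$, where $y\mapsto\tilde y$ is a fixed holomorphic lift of $D$ to $\C^2\setminus\{0\}$.

Lemma \ref{lem:compact} and Lemma \ref{lem:sheets}(iv) now show that the pairs $(\phi,\sigma_\phi)$, taken over all $m$, form a relatively compact set of holomorphic maps $D\to B\times\P^N$. Every limit as $m\to\infty$ is a pair $(t,\sigma)$, with $t$ constant, satisfying
\begin{equation}\label{eq:limit}
t\in S,\qquad\sigma(D)\subseteq X_t,\qquad\sigma^*T_{f_t}=c\,\mu_{g_t}|_D.
\end{equation}
By Lemma \ref{lem:sheets}(iii), a subsequence of the measures
$$\M_m=e^{-j_m}\sum_{\phi\in\mathcal S_m}\delta_{(\phi,\sigma_\phi)}$$
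converges to a finite nonzero measure $\M$, supported on pairs satisfying \eqref{eq:limit}.

Let $\chi\ge0$ be a continuous function with compact support in $B\times\P^N\times D$, and put
$$I_\chi(\phi,\sigma)=\int_D\chi(\phi(y),\sigma(y),y)\ (\phi,\id)^*T_g.$$
This depends continuously on $(\phi,\sigma)$, because $G_g$ is continuous. By \eqref{eq:green} and the disjointness of the sets $\phi(D)$,
$$\int I_\chi\,d\M_m=\sum_{\phi\in\mathcal S_m}\int_{\phi(D)}\chi\circ\Gamma_m\,d\mu_b\le\int\chi\,d\big((\Gamma_m)_*\mu_b\big).$$
Letting $m\to\infty$ and using Lemma \ref{lem:indep}, we obtain an inequality of measures on $B\times\P^N\times D$:
\begin{equation}\label{eq:dominate}
\int\delta_t\otimes(\sigma,\id)_*(\mu_{g_t}|_D)\,d\M(t,\sigma)\ \le\ \int\delta_t\otimes\mu_{X_t}\otimes\mu_{g_t}|_D\,d\mu_b(t).
\end{equation}

Project \eqref{eq:dominate} to $B$. Since $\mu_{g_t}(D)>0$ on $S$, the image of $\M$ in $B$ is at most $\mu_b$. So we can disintegrate $\M=\int\delta_t\otimes\M_t\,d\mu_b(t)$. For $\mu_b$-almost every $t$, the finite measure $\M_t$ is carried by maps $\sigma$ satisfying \eqref{eq:limit}, and
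\begin{equation}\label{eq:fiber}
\int(\sigma,\id)_*(\mu_{g_t}|_D)\,d\M_t(\sigma)\le\mu_{X_t}\otimes\mu_{g_t}|_D.
\end{equation}
As $\mu_b$ has no atoms, we can choose such a $t$ outside the countable set $B(\Qb)$, with $\M_t\ne0$. Then $g_t$ is the base change of $g$ under an embedding $F\hookrightarrow\C$, so it is not exceptional.

Let $\xi\ge0$ be continuous on $X_t$. By \eqref{eq:fiber},
$$\int\xi(\sigma(y))\,d\M_t(\sigma)\le\int\xi\,d\mu_{X_t}$$
for $\mu_{g_t}$-almost every $y\in D$. The left side is continuous in $y$, so the inequality holds for \emph{every} $y\in J(g_t)\cap D$. Thus, for every such $y$, the image of $\M_t$ under $\sigma\mapsto\sigma(y)$ is a nonzero measure bounded by $\mu_{X_t}$. Proposition \ref{prop:rigid} now applies to $f_t$, $X_t$ and $g_t$, and shows that $g_t$ is exceptional. This is a contradiction.
\end{proof}

The last ingredient is a standard fact about orbit closures.

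\begin{lem}\label{lem:orbit}
Let $\varphi$ be a finite endomorphism of a projective variety over $F$, and let $z$ be an $F$-point with infinite orbit. For some $r\ge1$, the Zariski closure of $\{\varphi^{rm}(z):m\ge1\}$ is geometrically irreducible and is mapped onto itself by $\varphi^r$.
\end{lem}

\begin{proof}
Let $O$ be the closure of the orbit of $z$. Its components are geometrically irreducible, because their $F$-points are dense. Since $O=\varphi(O)\cup\{z\}$, the map $\varphi$ permutes the components of positive dimension. Choose $r$ so that $\varphi^r$ fixes each of them and $\varphi^r(z)$ lies on one of them, say $Z$. The closure $Z'$ in the statement is contained in $Z$. Apart from finitely many points, $O$ is covered by $Z',\varphi(Z'),\ldots,\varphi^{r-1}(Z')$. So $\dim Z'\ge\dim Z$, and $Z'=Z$.
\end{proof}

Note that the hypotheses of Theorem \ref{thm:main} are preserved when $f$ and $g$ are replaced by iterates, and when $a$ and $b$ are replaced by points of their orbits.

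\begin{proof}[Proof of Theorem \ref{thm:main} in the case when $d=e$]
Apply Lemma \ref{lem:orbit} to $(f,g)$ and $(a,b)$. Let $Z$ be the resulting subvariety, which is invariant under $(f^r,g^r)$, and let $X$ be its image in $\P^N$. Proposition \ref{prop:nondense}, applied to $f^r$, $g^r$, $f^r(a)$ and $g^r(b)$ with $R=1$, gives $Z\ne X\times\P^1$. So $Z\to X$ is generically finite. Since $b$ has infinite orbit, $Z$ maps onto $\P^1$. We take $k=l=r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} in the general case]
It suffices to show that $d^k=e^l$ for some $k,l\ge1$, since the previous case then applies to $f^k$ and $g^l$. By Lemma \ref{lem:orbit}, we may assume that the orbit of $a$ is dense in a geometrically irreducible variety $X=f(X)$ of dimension $n\ge1$.

Put $j(i)=\lfloor i\log d/\log e\rfloor$, so that $1\le d^i/e^{j(i)}<e$. The closure of the set of points $(f^i(a),g^{j(i)}(b))$ has a component $Z_0$ that maps onto $X$. By Proposition \ref{prop:nondense} it has dimension $n$. It contains infinitely many of these points, so it also maps onto $\P^1$.

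The $n$-dimensional varieties $Z_i=(f^i,g^{j(i)})(Z_0)$ all lie in the closure of $\Omega_{e^2}$, which has dimension at most $n$ by Proposition \ref{prop:nondense}. So there are only finitely many of them, and $Z_i=Z_{i'}$ for some $i<i'$ with $j(i)<j(i')$. Put $k=i'-i$ and $l=j(i')-j(i)$. Then $(f^k,g^l)$ maps $Z_i$ onto itself.

Let $L$ and $M$ be the hyperplane classes of the two factors. Both $L^n\cdot Z_i$ and $L^{n-1}\cdot M\cdot Z_i$ are positive. Computing the degree of $(f^k,g^l)$ on $Z_i$ with each of them gives $d^{kn}=d^{k(n-1)}e^l$. Hence $d^k=e^l$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:const}]
Let $B$ be the smooth locus of $C$, and let $a$ and $b$ be the two projections. Their geometric canonical heights are their degrees, which are positive. Theorem \ref{thm:main} gives $k$, $l$ and a subvariety $Z$ over $F$, say of dimension $n$. We need only check that $Z$ is defined over $\Qb$.

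Let $\mathcal Z$ be the closure of $Z$ in $\overline B\times\P^N\times\P^1$, and put $q=d^k=e^l$. The map $(\id,f^k,g^l)$ has degree $q^n$ on $\mathcal Z$ and multiplies the class $L+M$ by $q$. Hence $(L+M)^{n+1}\cdot\mathcal Z=0$. So the image of $\mathcal Z$ in $\P^N\times\P^1$ has dimension $n$, and $\mathcal Z$ is the product of $\overline B$ with this image.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:class}]
(a) Since $f$ is not fibered, the variety $Z$ in Corollary \ref{cor:const} is a curve. This proves one implication. Conversely, suppose that $C$ is preperiodic under $(f^k,g^l)$. The finitely many curves in its orbit are finite over $\P^1$. So each of the infinitely many points of $C$ lying over a preperiodic point of $g$ has a finite orbit, and therefore has height zero.

(b) Fix $m\ge0$, and let $y$ be a periodic point of $g$, of period $p$. The points $x_s=\gamma_{m+ps}(y)$, for $s\ge0$, satisfy $f^p(x_{s+1})=x_s$. They have bounded height and are defined over one number field. By Northcott's theorem they form a finite set, so $x_0=\gamma_m(y)$ is periodic. Thus the graph of $\gamma_m$ contains infinitely many preperiodic points, and by (a) the curve $C_m=\gamma_m(\P^1)$ is preperiodic under $f$.

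Every periodic point of $C_m$ lies on the cycle of curves into which $C_m$ eventually falls. There are infinitely many such points, so $C_m$ belongs to that cycle. Since $f(C_{m+1})=C_m$, the cycle is the same for every $m$.
\end{proof}

\end{document}
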